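\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Def}[theorem]{Definition}
\newenvironment{definition}{\begin{Def} \rm}{\end{Def}}
\newtheorem{Exa}[theorem]{Example}
\newenvironment{example}{\begin{Exa} \rm}{\end{Exa}}
\newtheorem{Note}[theorem]{Note}
\newenvironment{note}{\begin{Note} \rm}{\end{Note}}
\newtheorem{Problem}[theorem]{Problem}
\newenvironment{problem}{\begin{Problem} \rm}{\end{Problem}}
\newenvironment{proof}{\medskip\noindent{\bf Proof.\ }}{\hfill$\Box$\medskip}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Span}{\operatorname{Span}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}

\begin{center}
\LARGE \bf
The multiplicities and the number of classes\\
of a $Q$-polynomial association scheme
\end{center}
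\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\smallskip

\begin{quote}
\small
\begin{center}
\bf Abstract
\end{center}
Let $\cX$ denote a symmetric association scheme with vertex set $X$ and $d$
classes. Assume that $\cX$ is $Q$-polynomial, with multiplicities
$\{m_i\}_{i=0}^d$. We prove (i), (ii) below:
\begin{itemize}
\item[(i)] $m_{i-1}m_{i+1} \leq m_i^2$ for $1 \leq i \leq d-1$.
\item[(ii)] $m_i \leq m_j$ for $0 \leq i \leq j \leq d-i$.
\end{itemize}
Part (i) implies the unimodality conjecture of Bannai and Ito, and part (ii)
implies a conjecture of Stanton. Now assume $m_1 \geq 3$. We show that the
inequality in (i) is strict. We show that if the eigenvalues of $\cX$ are
integers, then $2^d \leq |X| < 2^{m_1+1}$, and so $d \leq m_1$. The hypercubes
attain both bounds on $d$. With no assumption on the eigenvalues we show that
$9^{d/8} \leq |X| \leq 9^{m_1}$, and so $d \leq 8m_1$.
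\end{quote}

\section{$Q$-polynomial association schemes}

We first fix our terms.
Let $X$ denote a finite set and let $d$ denote a positive integer.
A {\em symmetric association scheme} $\cX$ on $X$ with $d$ {\em classes} is a
partition of $X \times X$ into nonempty symmetric relations $\{R_j\}_{j=0}^d$
such that $R_0$ is the diagonal, and such that for $(x,y) \in R_j$ the number
\[
 p^j_{ab} = |\{z \in X : (x,z) \in R_a,\ (y,z) \in R_b\}|
\]
depends only on $j,a,b$. The adjacency matrices $\{A_j\}_{j=0}^d$ of these
relations span a commutative algebra $\mathcal M$. Their eigenvalues are called
the {\em eigenvalues of $\cX$}. The primitive idempotents $\{E_i\}_{i=0}^d$ of
$\mathcal M$ are real and symmetric, and we take $E_0=|X|^{-1}J$, where $J$ is
the all-ones matrix. The rank $m_i$ of $E_i$ is called its {\em multiplicity}.
The algebra $\mathcal M$ is closed under the entrywise product $\circ$, and
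\[
 E_1 \circ E_i = |X|^{-1} \sum_{h=0}^d q^h_{1i}E_h \qquad (0 \leq i \leq d)
\]
for some nonnegative real numbers $q^h_{1i}$.

\begin{definition} \cite{D} \label{def:Q}
The scheme $\cX$ is {\em $Q$-polynomial} with respect to the ordering
$\{E_i\}_{i=0}^d$ whenever the following (i), (ii) hold for $0 \leq h,i \leq d$.
\begin{itemize}
\item[(i)] $q^h_{1i}=0$ if $|h-i|>1$.
\item[(ii)] $q^h_{1i} \neq 0$ if $|h-i|=1$.
\end{itemize}
If also $q^i_{1i}=0$ for all $i$, then $\cX$ is called {\em $Q$-bipartite}.
\end{definition}

\begin{note}
Exchanging the roles of the two products gives the {\em $P$-polynomial} schemes,
which are the schemes of distance-regular graphs. A scheme with both properties
yields a Leonard pair, and the theory of Leonard pairs grew out of this example
\cite{T:sub1}, \cite{T:Leonard}. We do {\em not} assume the $P$-polynomial
property. Thus we have only one of the two tridiagonal conditions that define a
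Leonard pair.
\end{note}

General references are \cite{BI}, \cite{BCN}, and the survey \cite{MT}.
For a distance-regular graph, counting arguments show that the valencies
$\{k_i\}_{i=0}^d$ are log-concave and that $k_i \leq k_j$ for
$i \leq j \leq d-i$ \cite[Propositions 4.1.6, 5.1.1]{BCN}.
Apart from the polygons, the diameter is at most $5\log_2|X|$ \cite{Py}.
It is also bounded by a linear function of any eigenvalue multiplicity that is
at least $3$ \cite{G}. A $Q$-polynomial scheme has no paths to count, and much
less has been known about the dual statements.

Bannai and Ito conjectured in 1984 that the multiplicities of a $Q$-polynomial
scheme are unimodal \cite{BI}. Stanton conjectured that $m_i \leq m_{i+1}$ and
$m_i \leq m_{d-i}$ for $i<d/2$; see \cite{CS}. Caughman and Sagan proved
Stanton's conjecture for dual thin schemes \cite{CS}. Pascasio proved it for
schemes that are also $P$-polynomial, using tridiagonal pairs \cite{P}.
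Martin and Williford showed that only finitely many $Q$-polynomial schemes have a
given $m_1 \geq 3$ \cite{MW}. Their argument passes through the kissing number in
dimension $m_1$. We know of no earlier bound on $d$ that is polynomial in $m_1$ or
logarithmic in $|X|$.

\medskip

Here is an outline of our results.
Let $\cX$ denote any $Q$-polynomial scheme. In Theorem \ref{thm:ineq} we show that
for nonnegative integers $a,b,c$ with $a+b+c \leq d$,
\[
 m_b\,m_{a+b+c} \leq m_{a+b}\,m_{b+c}, \qquad\qquad
 m_a\,m_c \leq m_{a+b}\,m_{b+c}.
\]
The two conjectures above follow. Now assume $m_1 \geq 3$. In Theorem
\ref{thm:strict} we show that the multiplicities are strictly log-concave.
In Theorem \ref{thm:bound} we show that
\[
 d \leq \log_2|X| < m_1+1,
\]
provided that the eigenvalues of $\cX$ are integers. The resulting bounds
$d \leq \log_2|X|$ and $d \leq m_1$ are sharp. For arbitrary eigenvalues we obtain
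bounds of the same form with weaker constants, which we do not claim to be sharp.

Our starting point is the switching element of Nomura and Terwilliger \cite{NT},
which reverses one of the flags attached to a Leonard pair. We encode the
switching elements at all base vertices in a space of symmetric tensors
(Note \ref{note:switch}). The projection onto this space has partial traces that
are again multiples of projections. Once this is known, the two inequalities above
are instances of the strong subadditivity and weak monotonicity of von Neumann
entropy \cite{LR}. We give direct proofs. The proof of the second inequality
follows an idea of Lin, Kim and Hsieh \cite{LKH}, and our treatment of equality
was suggested by \cite{HJPW}. To bound $d$ we reduce the vertex set modulo a
prime, as in Minkowski's treatment of finite groups of integer matrices. We then
apply the usual minimum distance argument for Reed--Muller codes; compare
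\cite{FP}. This part uses two published results, stated as Theorems
\ref{thm:suzuki} and \ref{thm:field}. The last section lists open problems.

\section{Polynomial functions and the switching element}

From now on $\cX$ denotes a scheme that is $Q$-polynomial with respect to
$\{E_i\}_{i=0}^d$, and we abbreviate $m=m_1$.
Let $V=\mathbb{C}^X$, with standard basis $\{e_x\}_{x \in X}$ and standard
Hermitian inner product $\langle\,,\rangle$, linear in the second argument.
We write $\dagger$ for the adjoint. We view the elements of $V$ as functions on
$X$ and multiply them pointwise. Put $V_i=E_iV$.

For $x \in X$ put $\hat{x}=E_1e_x$. This is a real vector in $V_1$, and
$\langle \hat{x},f\rangle=f(x)$ for $f \in V_1$. Let $\theta^*_j$ denote the
common value of the entries of $E_1$ on $R_j$. Thus
\begin{equation} \label{eq:theta}
 \langle \hat{x},\hat{y}\rangle = \theta^*_j \qquad \text{if } (x,y) \in R_j.
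\end{equation}
Let $E_1^{\circ i}$ denote the $i^{\text{th}}$ entrywise power of $E_1$, with
$E_1^{\circ 0}=J$.

\begin{lemma} \label{lem:basic}
The following (i), (ii) hold.
\begin{itemize}
\item[(i)] For $0 \leq i \leq d$ the matrix $E_1^{\circ i}$ is a linear
combination of $E_0,\ldots,E_i$, in which the coefficient $\gamma_i$ of $E_i$ is
positive.
\item[(ii)] The scalars $\{\theta^*_j\}_{j=0}^d$ are mutually distinct, and
$\theta^*_0$ is the largest. The map $x \mapsto \hat{x}$ is injective.
\end{itemize}
\end{lemma}

\begin{proof}
(i): Use Definition \ref{def:Q} and induction on $i$.

(ii): By (i) the matrices $\{E_1^{\circ i}\}_{i=0}^d$ are linearly independent, so
$E_1$ has $d+1$ distinct entries. The rest follows from (\ref{eq:theta}) and the
Cauchy--Schwarz inequality.
\end{proof}

\begin{definition} \label{def:T}
For $0 \leq i \leq d$ let $T_i : V \to V_1^{\otimes i}$ denote the linear map that
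sends $e_x \mapsto \hat{x}^{\otimes i}$ for $x \in X$. Here
$V_1^{\otimes 0}=\mathbb{C}$. Observe that
\begin{equation} \label{eq:T}
 T_i^\dagger T_i = E_1^{\circ i}, \qquad\qquad
 T_i^\dagger(f_1 \otimes \cdots \otimes f_i) = f_1 \cdots f_i
 \quad (f_1,\ldots,f_i \in V_1).
\end{equation}
\end{definition}

The following is well known; see \cite{CGS}.

\begin{lemma} \label{lem:poly}
For $0 \leq i \leq d$ the span of the products of $i$ functions from $V_1$
contains $V_i$ and is contained in $V_0+\cdots+V_i$. In particular, a polynomial
of degree at most $i$ in functions from $V_0+V_1$ lies in $V_0+\cdots+V_i$.
\end{lemma}

\begin{proof}
By (\ref{eq:T}) this span is the image of $T_i^\dagger$, which is the image of
$E_1^{\circ i}$. Now apply Lemma \ref{lem:basic}(i).
\end{proof}

\begin{note} \label{note:switch}
This note is for motivation only. Fix $x \in X$. Let $A^*$ (resp.\ $S^*$) denote
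the diagonal matrix with $(y,y)$-entry $|X|(E_1)_{xy}$
(resp.\ $|X|(E_d)_{xy}/m_d$). If $\cX$ is also $P$-polynomial, then $A_1,A^*$ act
on $\mathcal{M}e_x$ as a Leonard pair, and $S^*$ acts as its dual switching
element \cite[Theorem 6.6]{NT}. In any case Lemma \ref{lem:poly} gives
\[
 S^*(V_0+\cdots+V_i) \subseteq V_{d-i}+\cdots+V_d \qquad (0 \leq i \leq d);
\]
compare \cite[Theorem 9.1]{NT}. We could conclude $m_i \leq m_{d-i}$ if
$E_{d-i}S^*$ were injective on $V_i$. This fails already for Hamming schemes on
three letters. The blocks $E_{d-i}S^*E_i$ are all encoded in the tensor
$T_dE_de_x$, since its inner product with $f_1 \otimes \cdots \otimes f_d$ is a
constant times the sum of the entries of $S^*(f_1 \cdots f_d)$. As $x$ varies
these tensors span the space $W_d$ defined below.
\end{note}

\section{The projections $P_i$}

\begin{definition} \label{def:P}
For $0 \leq i \leq d$ define
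\[
 W_i = T_iV_i, \qquad\qquad P_i = \gamma_i^{-1}\,T_iE_iT_i^\dagger.
\]
\end{definition}

By (\ref{eq:T}) and Lemma \ref{lem:basic}(i), the map $\gamma_i^{-1/2}T_i$ is an
isometry on $V_i$, and
\begin{equation} \label{eq:kill}
 T_iE_h=0 \qquad (i<h \leq d).
\end{equation}
So $W_i$ has dimension $m_i$, and $P_i$ is the orthogonal projection of
$V_1^{\otimes i}$ onto $W_i$. The space $W_i$ has a basis of real vectors, and it
consists of symmetric tensors. In particular $P_i$ is unchanged by a permutation
of the tensor factors. Note that $P_1$ is the identity on $V_1$.

Recall that the {\em partial trace} over $U$ of an operator on $U \otimes U'$ is
defined by linearity from $Y \otimes Y' \mapsto \tr(Y)\,Y'$.

\begin{lemma} \label{lem:ptrace}
Let $a,b$ denote nonnegative integers with $a+b \leq d$. Then the following
(i), (ii) hold.
\begin{itemize}
\item[(i)] The partial trace of $P_{a+b}$ over any $b$ of the tensor factors is
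$(m_{a+b}/m_a)P_a$.
\item[(ii)] $W_{a+b}$ is contained in each of $W_a \otimes V_1^{\otimes b}$ and
$V_1^{\otimes b} \otimes W_a$.
\end{itemize}
\end{lemma}

\begin{proof}
(i): By induction we may assume $b=1$. Put $i=a+1$. We have
\[
 \gamma_iP_i = \sum_{x,y \in X}(E_i)_{xy}\,(\hat{x}\hat{y}^\dagger)^{\otimes i},
 \qquad\qquad \tr(\hat{x}\hat{y}^\dagger)=(E_1)_{xy}.
\]
So the partial trace of $\gamma_iP_i$ over one factor is
$T_a(E_1 \circ E_i)T_a^\dagger$. By Definition \ref{def:Q} the matrix
$E_1 \circ E_i$ is a linear combination of the $E_h$ with $h \geq a$.
By (\ref{eq:kill}) only the term $h=a$ contributes. So the partial trace of $P_i$
is a scalar multiple of $P_a$. Taking traces, we find that the scalar is
$m_i/m_a$.

(ii): By (i) the product of the orthogonal projections $(I-P_a) \otimes I$ and
$P_{a+b}$ has trace zero. The trace of a product of two orthogonal projections is
the squared Hilbert--Schmidt norm of that product, so the product is zero. This
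gives the first inclusion, and the second follows by symmetry.
\end{proof}

\section{Two inequalities for the multiplicities}

In this section we prove the conjectures of Bannai--Ito and Stanton.

\begin{theorem} \label{thm:ineq}
Let $\cX$ denote a $Q$-polynomial scheme with multiplicities $\{m_i\}_{i=0}^d$.
Then the following (i), (ii) hold for all nonnegative integers $a,b,c$ with
$a+b+c \leq d$.
\begin{itemize}
\item[(i)] $m_b\,m_{a+b+c} \leq m_{a+b}\,m_{b+c}$.
\item[(ii)] $m_a\,m_c \leq m_{a+b}\,m_{b+c}$.
\end{itemize}
If equality holds in (i), then the operators $P_{a+b} \otimes I$ and
$I \otimes P_{b+c}$ on $V_1^{\otimes(a+b+c)}$ commute.
\end{theorem}

\begin{proof}
We work in $V_1^{\otimes a} \otimes V_1^{\otimes b} \otimes V_1^{\otimes c}$. Put
\[
 P=P_{a+b} \otimes I, \qquad P'=I \otimes P_{b+c}, \qquad P''=P_{a+b+c}.
\]
By Lemma \ref{lem:ptrace}(ii) the image of $P''$ is contained in the images of
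$P$ and $P'$.

(i): We compute $\tr(PP')$ by first taking the partial traces over
$V_1^{\otimes a}$ and $V_1^{\otimes c}$. By Lemma \ref{lem:ptrace}(i),
\[
 \tr(PP') = \tr\Bigl(\frac{m_{a+b}}{m_b}P_b \cdot \frac{m_{b+c}}{m_b}P_b\Bigr)
          = \frac{m_{a+b}\,m_{b+c}}{m_b}.
\]
Each of $P-P''$, $P'-P''$ is an orthogonal projection, and their product is
$PP'-P''$. Therefore
\[
 \frac{m_{a+b}\,m_{b+c}}{m_b}-m_{a+b+c} = \tr(PP'-P'') = \|PP'-P''\|^2 \geq 0,
\]
where the norm is the Hilbert--Schmidt norm. This proves (i). If equality holds
then $PP'=P''$, and taking adjoints gives $P'P=P''$.

(ii): We use coordinates with respect to a real orthonormal basis for $V_1$.
Let $\{\phi_s\}$ (resp.\ $\{\psi_t\}$) denote a real orthonormal basis for
$W_{a+b}$ (resp.\ $W_{b+c}$). Write $\phi_s$ as an $m^a \times m^b$ matrix
$\Phi_s$, and write $\psi_t$ as an $m^b \times m^c$ matrix $\Psi_t$.
In these terms Lemma \ref{lem:ptrace}(i) asserts
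\begin{equation} \label{eq:frames}
 \sum_s \Phi_s\Phi_s^{\top} = \frac{m_{a+b}}{m_a}P_a, \qquad\qquad
 \sum_t \Psi_t^{\top}\Psi_t = \frac{m_{b+c}}{m_c}P_c.
\end{equation}
Pick a real unit vector $\omega \in W_{a+b+c}$. It is fixed by $P$ and $P'$, so
\[
 \omega = \sum_s \phi_s \otimes \eta_s = \sum_t \xi_t \otimes \psi_t
\]
for some real vectors $\eta_s \in V_1^{\otimes c}$ and
$\xi_t \in V_1^{\otimes a}$. We have $\sum_s\|\eta_s\|^2=\sum_t\|\xi_t\|^2=1$.
Take the inner product of the two expressions for $\omega$. Using the
Cauchy--Schwarz inequality and (\ref{eq:frames}) we find
\begin{align*}
 1 = \sum_{s,t}\langle \Phi_s^{\top}\xi_t,\ \Psi_t\eta_s\rangle
 &\leq \Bigl(\sum_{s,t}\|\Phi_s^{\top}\xi_t\|^2\Bigr)^{1/2}
       \Bigl(\sum_{s,t}\|\Psi_t\eta_s\|^2\Bigr)^{1/2} \\
 &\leq \Bigl(\frac{m_{a+b}}{m_a}\Bigr)^{1/2}\Bigl(\frac{m_{b+c}}{m_c}\Bigr)^{1/2}.
\end{align*}
This proves (ii).
\end{proof}

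\begin{corollary} \label{cor:conj}
For every $Q$-polynomial scheme the following (i), (ii) hold.
\begin{itemize}
\item[(i)] $m_{i-1}m_{i+1} \leq m_i^2$ for $1 \leq i \leq d-1$. In particular the
sequence $\{m_i\}_{i=0}^d$ is unimodal.
\item[(ii)] $m_i \leq m_j$ for $0 \leq i \leq j \leq d-i$. In particular
$m_i \leq m_{i+1}$ and $m_i \leq m_{d-i}$ for $0 \leq i<d/2$.
\end{itemize}
\end{corollary}

\begin{proof}
Set $(a,b,c)=(1,i-1,1)$ in Theorem \ref{thm:ineq}(i), and set
$(a,b,c)=(i,j-i,i)$ in Theorem \ref{thm:ineq}(ii).
\end{proof}

\section{The case of equality}

For a polygon we have $m_i=2$ for $1 \leq i \leq d-1$, so equality can occur in
Corollary \ref{cor:conj}(i). We now show that it cannot occur when $m \geq 3$.

\begin{lemma} \label{lem:diag}
Assume $m_{i-1}m_{i+1}=m_i^2$ for some $i$ with $2 \leq i \leq d-1$. Then $V_1$
has an orthonormal basis $\{u_s\}_{s=1}^m$ such that the tensors
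$\{u_s \otimes u_s\}_{s=1}^m$ span $W_2$.
\end{lemma}

\begin{proof}
Let $\{e_{\alpha\beta}\}$ denote the matrix units for an orthonormal basis of
$V_1$. Since $P_i$ is unchanged by permuting the factors, we may write
\[
 P_i = \sum_{\alpha,\beta} e_{\alpha\beta} \otimes M_{\alpha\beta}
     = \sum_{\alpha,\beta} M_{\alpha\beta} \otimes e_{\alpha\beta}.
\]
By Lemma \ref{lem:ptrace}(ii) we may view the $M_{\alpha\beta}$ as operators on
$W_{i-1}$. By Theorem \ref{thm:ineq} the operators
$\sum e_{\alpha\beta} \otimes M_{\alpha\beta} \otimes I$ and
$\sum I \otimes M_{\alpha\beta} \otimes e_{\alpha\beta}$ commute. So the
$M_{\alpha\beta}$ mutually commute. Also
$M_{\alpha\beta}^\dagger=M_{\beta\alpha}$. Therefore $W_{i-1}$ has an orthonormal
basis $\{w_s\}$ of common eigenvectors, and
\[
 P_i = \sum_s \Pi_s \otimes w_sw_s^\dagger
\]
for some orthogonal projections $\Pi_s$ on $V_1$. By Lemma \ref{lem:ptrace}(i) we
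have $\tr\Pi_s=m_i/m_{i-1}$, so $\Pi_s \neq 0$.

Let $u_s$ denote a unit vector in the image of $\Pi_s$. The tensor
$u_s \otimes w_s$ lies in $W_i$, so it is symmetric. This forces $w_s$ to be a
scalar multiple of $u_s^{\otimes(i-1)}$. Since $i \geq 2$, the vector $w_s$
determines $u_s$ up to a scalar, so $\Pi_s=u_su_s^\dagger$. The $u_s$ are mutually
orthogonal because the $w_s$ are. We have shown
$P_i=\sum_s(u_su_s^\dagger)^{\otimes i}$. Taking partial traces, we obtain
$P_2=\sum_s(u_su_s^\dagger)^{\otimes 2}$ and $P_1=\sum_s u_su_s^\dagger$.
The result follows.
\end{proof}

\begin{theorem} \label{thm:strict}
Let $\cX$ denote a $Q$-polynomial scheme with $m_1 \geq 3$. Then the following
(i), (ii) hold.
\begin{itemize}
\item[(i)] $m_{i-1}m_{i+1}<m_i^2$ for $1 \leq i \leq d-1$.
\item[(ii)] $m_i<m_j$ for $0 \leq i<j<d-i$.
\end{itemize}
\end{theorem}

\begin{proof}
(i): The tensors in $W_2$ are symmetric, so $m_2 \leq \binom{m+1}{2}<m^2$.
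This settles the case $i=1$. Suppose that equality holds for some $i \geq 2$, and
let $\{u_s\}_{s=1}^m$ be from Lemma \ref{lem:diag}. By (\ref{eq:T}) the
multiplication map $T_2^\dagger$ sends $W_2$ bijectively onto $V_2$. It sends the
orthogonal complement of $W_2$ into $V_0+V_1$. Hence
\begin{equation} \label{eq:us}
 \{u_s^2\}_{s=1}^m \text{ is a basis for } V_2, \qquad\qquad
 u_su_t \in V_0+V_1 \quad (s \neq t).
\end{equation}
For $s \neq t$ write $u_su_t=C_{st}+\sum_v C_{st}^vu_v$ with scalar coefficients.
Let $s,t,v$ be mutually distinct. By (\ref{eq:us}) the $V_2$-component of
$(u_su_t)u_v$ is $C_{st}^vu_v^2$, and that of $u_s(u_tu_v)$ is $C_{tv}^su_s^2$.
These are equal, so $C_{st}^v=0$. Thus
\begin{equation} \label{eq:span}
 u_su_t \in \Span\{1,u_s,u_t\} \qquad (s \neq t).
\end{equation}

The space $W_2$ is closed under complex conjugation, and its only decomposable
tensors are the scalar multiples of the $u_s \otimes u_s$. So for each $s$ there
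is an index $s'$ such that $\overline{u}_s$ is a scalar multiple of $u_{s'}$.
We have $s' \neq s$, since $u_s^2$ is orthogonal to $V_0$ and $|u_s|^2$ is not.
By (\ref{eq:span}) the function $|u_s|^2$ lies in
$\Span\{1,u_s,\overline{u}_s\}$. Since $u_s^2$ is orthogonal to $V_1$ we have
$\sum_x u_s(x)^2\,\overline{u}_s(x)=0$. So $|u_s|^2$ is orthogonal to
$\overline{u}_s$, and by conjugation to $u_s$. Therefore $|u_s|^2$ is a nonzero
constant, for every $s$.

Fix $s$. Since $m \geq 3$ we can pick $t \notin \{s,s'\}$. The function $u_su_t$
is orthogonal to $1$ because $t \neq s'$. It is orthogonal to $u_s$ and $u_t$
because $|u_s|^2$ and $|u_t|^2$ are constant. Now $u_su_t=0$ by (\ref{eq:span}).
This is a contradiction, since neither $u_s$ nor $u_t$ has a zero.

(ii): By (i) we have $m_j>\min\{m_i,m_{j+1}\}$, and this minimum is $m_i$ by
Corollary \ref{cor:conj}(ii).
\end{proof}

\section{Closed equivalence relations}

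We turn to the number of classes. We first need some facts about imprimitivity.
Call an equivalence relation on $X$ {\em closed} whenever it is a union of some of
the $R_j$. Call it {\em proper} whenever it is neither $R_0$ nor $X \times X$.
The classes of a closed equivalence relation all have the same size. The functions
that are constant on these classes form a space $\sum_{i \in T}V_i$, where the span
of $\{E_i\}_{i \in T}$ is closed under $\circ$ \cite[Section 2.4]{BCN}.

The next theorem is due to Suzuki \cite{S1}, apart from two exceptional cases
that were ruled out in \cite{CeS} and \cite{TT}.

\begin{theorem} {\rm \cite{S1}, \cite{CeS}, \cite{TT}} \label{thm:suzuki}
Assume $m \geq 3$. For a proper closed equivalence relation, the above set $T$
satisfies one of the following (i), (ii).
\begin{itemize}
\item[(i)] $T=\{0,2,4,\ldots\}$ and $\cX$ is $Q$-bipartite.
\item[(ii)] $T=\{0,d\}$.
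\end{itemize}
\end{theorem}

In case (i) the matrix $E_1 \circ E_1$ is a linear combination of $E_0,E_2$.
So $\langle\hat{x},\hat{y}\rangle^2=\langle\hat{x},\hat{x}\rangle^2$ for
equivalent $x,y$. It follows that each class is a pair $\{x,y\}$ with
$\hat{y}=-\hat{x}$. We call this relation the {\em pair relation}.

In case (ii) we call the classes {\em fibers}, and we call the relation the
{\em fiber relation}. Let $F$ denote the set of indices $j$ such that $R_j$ is
contained in the fiber relation. The following facts belong to the theory
developed in \cite{MMW}, \cite{DMM}. We include a short proof.

\begin{lemma} \label{lem:fiber}
Assume $d \geq 3$, and assume that the fiber relation exists. Then the following
(i), (ii) hold for each fiber $X'$.
\begin{itemize}
\item[(i)] The vectors $\{\hat{z}\}_{z \in X'}$ span $V_1$.
\item[(ii)] Let $j \in F$ and $(u,v) \in R_j$. Let $a,b \in F$ if $u \in X'$, and
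let $a,b \notin F$ if $u \notin X'$. Then there exists $z \in X'$ with
$(u,z) \in R_a$ and $(v,z) \in R_b$ if and only if $p^j_{ab} \neq 0$.
\end{itemize}
\end{lemma}

\begin{proof}
The difference of the characteristic functions of two fibers lies in $V_d$.
So by Lemma \ref{lem:poly}, a polynomial of degree at most $d-1$ in functions from
$V_1$ has the same sum over every fiber.

(i): Apply this to $f^2$, where $f \in V_1$ is real and nonzero. We find that $f$
does not vanish on $X'$.

(ii): This is clear if $u \in X'$, so assume $u \notin X'$. Let $\varepsilon_l$
denote the entry of $E_d$ on $R_l$. Since $E_0+E_d$ is the projection onto the
functions that are constant on fibers, $\varepsilon_l$ is positive for $l \in F$
and negative for $l \notin F$. For $0 \leq h<d$ we have
\[
 \sum_{l=0}^d |R_l|\,\varepsilon_l\,(\theta^*_l)^h=\tr(E_dE_1^{\circ h})=0.
\]
So $|R_l|\varepsilon_l$ is a constant multiple of
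$\prod_{k \neq l}(\theta^*_l-\theta^*_k)^{-1}$. Thus the signs of the
$\varepsilon_l$ alternate when the $\theta^*_l$ are listed in decreasing order,
starting with $\varepsilon_0>0$. Hence exactly $\lceil d/2 \rceil$ indices lie
outside $F$.

Let $f_a$ denote the polynomial of degree $\lceil d/2 \rceil-1$ such that
$f_a(\theta^*_l)=\delta_{al}$ for $l \notin F$, and define $f_b$ similarly.
The function
$z \mapsto f_a(\langle\hat{u},\hat{z}\rangle)f_b(\langle\hat{v},\hat{z}\rangle)$
has degree at most $d-1$. Its sum over a fiber not containing $u$ counts the $z$
in that fiber with $(u,z) \in R_a$ and $(v,z) \in R_b$. So these counts are all
equal, and they add up to $p^j_{ab}$.
\end{proof}

\section{Reduction modulo a prime}

Let $\mathbb{K} \subseteq \mathbb{R}$ denote the field generated by the eigenvalues
of $\cX$. It contains the entries of each $E_i$. Martin and Williford deduced the
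following from Suzuki's work on multiple $Q$-polynomial orderings \cite{S2}.

\begin{theorem} {\rm \cite{MW}} \label{thm:field}
Assume $m \geq 3$. Then $[\mathbb{K}:\mathbb{Q}] \leq 2$.
\end{theorem}

\begin{definition} \label{def:lattice}
Let $\cO$ denote the localization of the ring of integers of $\mathbb{K}$ at a
nonzero prime ideal. Let $\pi$ generate the maximal ideal of $\cO$, and let $r$
denote the order of the field $\cO/\pi\cO$. Define
\[
 \Lambda=\sum_{x,y \in X}\cO\,(\hat{x}-\hat{y}), \qquad\qquad
 \mathcal{I}=\sum_{a,b=0}^d\cO\,(\theta^*_a-\theta^*_b).
\]
\end{definition}

Since $\sum_x\hat{x}=0$, the differences $\hat{x}-\hat{y}$ span $V_1$. They have
entries in $\mathbb{K}$, so $\Lambda$ is a free $\cO$-module of rank $m$. The module
$\mathcal{I}$ is nonzero and finitely generated, so
$\mathcal{I} \neq \pi\mathcal{I}$. By (\ref{eq:theta}),
\begin{equation} \label{eq:LI}
 \langle\Lambda,\hat{z}\rangle \subseteq \mathcal{I} \qquad (z \in X).
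\end{equation}

\begin{theorem} \label{thm:inject}
Assume $d \geq 3$ and $m \geq 3$. Let $x,y$ denote distinct vertices such that
$\hat{x}-\hat{y} \in \pi\Lambda$. Then the following (i), (ii) hold.
\begin{itemize}
\item[(i)] $\cX$ is $Q$-bipartite and $\hat{y}=-\hat{x}$.
\item[(ii)] $r$ is even.
\end{itemize}
\end{theorem}

\begin{proof}
(i): Suppose not. By Theorem \ref{thm:suzuki}, a closed equivalence relation that
contains $(x,y)$ is then either $X \times X$ or the fiber relation. For
$u,v \in X$ define a function $h_{uv}$ on $X$ by
\[
 h_{uv}(z)=\langle\hat{u}-\hat{v},\hat{z}\rangle \qquad (z \in X).
\]
Observe that $h_{uv}+h_{vw}=h_{uw}$. For $(u,v) \in R_j$ the set of values of
$h_{uv}$ is $\{\theta^*_a-\theta^*_b : p^j_{ab} \neq 0\}$, and
$h_{uv}(u)=\theta^*_0-\theta^*_j$.

Write $u \sim v$ whenever all the values of $h_{uv}$ lie in $\pi\mathcal{I}$.
By the above comments $\sim$ is a closed equivalence relation. It is not
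$X \times X$, since $\mathcal{I} \neq \pi\mathcal{I}$. By (\ref{eq:LI}) we have
$x \sim y$. So $\sim$ is the fiber relation. In particular $x,y$ lie in the same
fiber.

Let $\mathcal{I}'$ denote the $\cO$-span of the differences
$\theta^*_a-\theta^*_b$ such that $a,b$ are both in $F$ or both outside $F$.
This is nonzero, so $\mathcal{I}' \neq \pi\mathcal{I}'$. For $z,z'$ in the same
fiber we have $\langle\hat{u},\hat{z}-\hat{z}'\rangle \in \mathcal{I}'$ for all
$u \in X$, and so
\begin{equation} \label{eq:LI2}
 \langle\Lambda,\hat{z}-\hat{z}'\rangle \subseteq \mathcal{I}'.
\end{equation}
We define two more relations, each contained in the fiber relation.
For $u,v$ in the same fiber, write
\begin{itemize}
\item[] $u \approx v$ whenever $h_{uv}$ is constant modulo $\pi\mathcal{I}'$ on
each fiber;
\item[] $u \equiv v$ whenever all the values of $h_{uv}$ lie in $\pi\mathcal{I}'$.
\end{itemize}
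Let $j \in F$ and $(u,v) \in R_j$. By Lemma \ref{lem:fiber}(ii), the set of values
of $h_{uv}$ on a given fiber depends only on $j$ and on whether that fiber
contains $u$. Therefore $\approx$ and $\equiv$ are closed equivalence relations.

By (\ref{eq:LI2}) we have $x \approx y$, so $\approx$ is the fiber relation.
We claim that $\equiv$ is not the fiber relation. Suppose that it is. Then
$\theta^*_0-\theta^*_j \in \pi\mathcal{I}'$ for $j \in F$. For $a,b \notin F$,
pick a vertex $z$ and a fiber not containing $z$. By Lemma \ref{lem:fiber}(ii) with
$j=0$, this fiber contains vertices $u,v$ with $(z,u) \in R_a$ and
$(z,v) \in R_b$. So $\theta^*_a-\theta^*_b=h_{uv}(z) \in \pi\mathcal{I}'$.
Now $\mathcal{I}'=\pi\mathcal{I}'$, which is false. The claim is proved.
By Theorem \ref{thm:suzuki} the relation $\equiv$ is $R_0$ or the pair relation.

Fix $u \in X$ and $j \in F$, and let $(u,v),(u,v') \in R_j$. On each fiber the
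functions $h_{uv}$, $h_{uv'}$ have the same set of values, and each is constant
modulo $\pi\mathcal{I}'$. Hence $v \equiv v'$, and so $\hat{v}'=\pm\hat{v}$.
Thus $u$ is related by $R_j$ to at most two vertices. If there is only one such
vertex $v$, then $\hat{v}=E_1A_je_u$ is a scalar multiple of $\hat{u}$. If there
are two, then their vectors are opposite and $\theta^*_j=0$. This happens for at
most one $j$. So the vectors of the fiber containing $u$ span a space of dimension
at most $2$. This contradicts Lemma \ref{lem:fiber}(i), since $m \geq 3$.

(ii): By (i) we have $2\hat{x} \in \pi\Lambda$. If $r$ is odd then
$\hat{x} \in \pi\Lambda$, so every $\theta^*_j$ lies in $\pi\mathcal{I}$ by
(\ref{eq:LI}). This contradicts $\mathcal{I} \neq \pi\mathcal{I}$.
\end{proof}

\section{Bounds on the number of classes}

We start with a standard fact about polynomials over a finite field.

\begin{lemma} \label{lem:isolate}
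Let $\mathbb{F}$ denote a field of order $r$, and let $Z$ denote a nonempty subset
of $\mathbb{F}^m$. Then there exists a polynomial over $\mathbb{F}$ of degree at
most $(r-1)\log_r|Z|$ that is nonzero at exactly one point of $Z$.
\end{lemma}

\begin{proof}
We use induction on $|Z|$. Assume $|Z|>1$; otherwise take the polynomial $1$.
Some coordinate takes $s \geq 2$ values on $Z$. Let $Z'$ denote the set of points
of $Z$ where it takes a least frequent value, so that $|Z'| \leq |Z|/s$. Multiply
the polynomial for $Z'$ by $s-1$ linear factors that vanish at the other values.
The degree bound follows, since $s-1 \leq (r-1)\log_r s$ for $1 \leq s \leq r$ by
the concavity of the logarithm.
\end{proof}

The space $V_d$ has a basis with entries in $\mathbb{K}$. Referring to Definition
\ref{def:lattice}, fix $g \in V_d$ whose entries lie in $\cO$ and are not all in
$\pi\cO$. By Lemma \ref{lem:poly},
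\begin{equation} \label{eq:null}
 \sum_{x \in X}g(x)f(\hat{x})=0
\end{equation}
for every polynomial $f$ on $V_1$ of degree less than $d$.

\begin{lemma} \label{lem:caseA}
Assume $\hat{x}-\hat{y} \notin \pi\Lambda$ for all distinct $x,y \in X$. Then
\[
 r^{d/(r-1)} \leq |X| \leq r^m.
\]
\end{lemma}

\begin{proof}
Fix $x_0 \in X$ and a basis for $\Lambda$. Sending $x$ to the coordinates of
$\hat{x}-\hat{x}_0$ modulo $\pi$ embeds $X$ in $(\cO/\pi\cO)^m$. This gives the
upper bound. Let $Z$ denote the image of the set of $x$ with
$g(x) \notin \pi\cO$. Lift the polynomial from Lemma \ref{lem:isolate} to a
polynomial of the same degree with coefficients in $\cO$. For this polynomial,
exactly one term of the sum in (\ref{eq:null}) is nonzero modulo $\pi$. So its
degree is at least $d$, and $d \leq (r-1)\log_r|X|$.
\end{proof}

\begin{lemma} \label{lem:caseB}
Assume $d \geq 3$, $m \geq 3$, $\mathbb{K}=\mathbb{Q}$, and $\pi=2$. Assume
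$\hat{x}-\hat{y} \in 2\Lambda$ for some distinct $x,y \in X$. Then
\[
 2^d \leq |X| \leq 2^{m+1}-2.
\]
\end{lemma}

\begin{proof}
By Theorem \ref{thm:inject} we have $\hat{y}=-\hat{x}$. So $\hat{x} \in \Lambda$,
and hence $\hat{z} \in \Lambda$ for all $z \in X$. Also some $\theta^*_j$ equals
$-\theta^*_0$, so each $z$ has a partner $z'$ with $\hat{z}'=-\hat{z}$.
Let $Y$ denote the image of $\{\hat{z}\}_{z \in X}$ in
$\Lambda/2\Lambda \cong \mathbb{F}_2^m$. Then $Y$ spans $\mathbb{F}_2^m$, and
$|X|=2|Y|$ by Theorem \ref{thm:inject}.

Divide the inner product by a generator of $\mathcal{I}$, and call the resulting
form $(\,,)$. By (\ref{eq:LI}) this form is $\cO$-valued on $\Lambda$. By the
definition of $\mathcal{I}$, for each $z \in X$ there exists $u \in X$ such that
$(\hat{z},\hat{u})$ is a unit. So the form is nonzero modulo $2$, and
$0 \notin Y$. This gives the upper bound.

Let $X^+$ contain one vertex from each pair $\{z,z'\}$. By Lemma \ref{lem:poly} we
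have $g(z')=(-1)^dg(z)$. So for a homogeneous polynomial $f$ of degree $d-2$, line
(\ref{eq:null}) becomes
\[
 \sum_{z \in X^+}g(z)f(\hat{z})=0.
\]
Let $Z \subseteq Y$ denote the image of the set of $z \in X^+$ with
$g(z) \notin 2\cO$. This set is nonempty. By the above equation, no homogeneous
polynomial of degree $d-2$ over $\mathbb{F}_2$ is nonzero at exactly one point of
$Z$.

Let $\ell$ denote a linear form on $\mathbb{F}_2^m$ that does not vanish on $Z$,
and let $Z_\ell$ denote the set of points of $Z$ where $\ell=1$. We claim
\begin{equation} \label{eq:Zl}
 |Z_\ell| \geq 2^{d-2}.
\end{equation}
Otherwise Lemma \ref{lem:isolate} gives a polynomial of degree less than $d-2$
that is nonzero at exactly one point of $Z_\ell$. For each $i$, multiply its
homogeneous component of degree $i$ by $\ell^{\,d-2-i}$. The result is homogeneous
of degree $d-2$ and is nonzero at exactly one point of $Z$. This is impossible, so
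(\ref{eq:Zl}) holds.

Let $h$ denote the dimension of the span of $Z$. We have $|Z_\ell| \leq 2^{h-1}$,
so $h \geq d-1$. Summing (\ref{eq:Zl}) over the $2^h-1$ nonzero linear forms on
this span gives $2^{h-1}|Z| \geq (2^h-1)2^{d-2}$. In other words
\[
 |Z| \geq 2^{d-1}-2^{d-1-h}.
\]
Suppose $|X|<2^d$, so that $|Y| \leq 2^{d-1}-1$. Then $h=d-1$, $Y=Z$, and
$|Y|=2^h-1$. Since $Y$ spans $\mathbb{F}_2^m$, it consists of all the nonzero
vectors in $\mathbb{F}_2^m$.

Let $N$ denote the common value of $(\hat{z},\hat{z})$. Let $u,v \in X$ have
distinct images in $Y$. There exist $z \in X$ and $\lambda \in \Lambda$ such that
$\hat{z}=\hat{u}+\hat{v}+2\lambda$. Comparing norms, we obtain
$N \equiv -2(\hat{u},\hat{v}) \pmod 4$. So $N$ is even, and modulo $2$ the form
takes the same value $c$ on every pair of distinct nonzero vectors. Since
$m \geq 3$ there are independent $y_1,y_2,y_3 \in \mathbb{F}_2^m$, and
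$c=(y_1,y_2+y_3)=2c=0$. Now the form is zero modulo $2$, a contradiction.
We conclude $|X| \geq 2^d$.
\end{proof}

\begin{theorem} \label{thm:bound}
Let $\cX$ denote a $Q$-polynomial scheme with vertex set $X$, with $d$ classes,
and with $m_1 \geq 3$. Then the following (i)--(iii) hold.
\begin{itemize}
\item[(i)] If the eigenvalues of $\cX$ are integers, then
$2^d \leq |X|<2^{m_1+1}$. In particular $d \leq m_1$.
\item[(ii)] If $\cX$ is not $Q$-bipartite, then $4^{d/3} \leq |X| \leq 4^{m_1}$.
In particular $d \leq 3m_1$.
\item[(iii)] In all cases $9^{d/8} \leq |X| \leq 9^{m_1}$.
In particular $d \leq 8m_1$.
\end{itemize}
\end{theorem}

\begin{proof}
If $d \leq 2$ then $4 \leq |X| \leq 1+m+\binom{m+1}{2}<2^{m+1}$, and (i)--(iii)
follow. Assume $d \geq 3$.

(i): We have $\mathbb{K}=\mathbb{Q}$. Take $\pi=2$ in Definition \ref{def:lattice},
and apply Lemma \ref{lem:caseA} or Lemma \ref{lem:caseB}.

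(ii): Take a prime ideal that divides $2$. By Theorem \ref{thm:field} we have
$r \in \{2,4\}$. Lemma \ref{lem:caseA} applies by Theorem \ref{thm:inject}(i).

(iii): Take a prime ideal that divides $3$. By Theorem \ref{thm:field} we have
$r \in \{3,9\}$. Lemma \ref{lem:caseA} applies by Theorem \ref{thm:inject}(ii).
\end{proof}

\begin{example}
The $d$-cube has $|X|=2^d$ and $m_1=d$, so both bounds on $d$ in Theorem
\ref{thm:bound}(i) are attained for every $d \geq 3$. The scheme on the $24$ roots
of $D_4$ has $d=m_1=4$, so the upper bound on $|X|$ cannot be replaced by
$2^{m_1}$. The hexagon has integer eigenvalues, with $d=3$, $m_1=2$, and $|X|=6$.
So the hypothesis $m_1 \geq 3$ is needed.
\end{example}

\section{Open problems}

In the problems below, $\cX$ denotes a $Q$-polynomial scheme with $m_1 \geq 3$.

\begin{problem}
Decide whether $2^d \leq |X|$ and $d \leq m_1$ when some eigenvalue of $\cX$ is
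irrational. Such schemes exist with $d$ arbitrarily large \cite{MoW}.
\end{problem}

\begin{problem}
Decide whether $m_i \geq \binom{d}{i}$ for $0 \leq i \leq d$.
By Corollary \ref{cor:conj}(ii) it suffices to consider $i \leq d/2$.
\end{problem}

\begin{problem}
Find all $\cX$ for which $d=m_1$, and all $\cX$ for which $|X|=2^d$.
\end{problem}

\begin{problem}
Bannai and Ito conjectured that a primitive $Q$-polynomial scheme with
sufficiently many classes is $P$-polynomial \cite{BI}. Our results do not settle
this. Prove it under the assumption $m_1 \leq Cd$, where $C$ is a fixed constant.
\end{problem}

\bigskip\noindent
{\bf Keywords.}
Association scheme, $Q$-polynomial, multiplicity, log-concavity, Leonard pair,
switching element.

\noindent
{\bf 2020 Mathematics Subject Classification.}
05E30, 05A20, 15A69.

\end{document}
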